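\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\polylog}{polylog}

\title{Subsets of $\ell_1$ without Large Euclidean Subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
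\maketitle

\begin{abstract}
We study the nonlinear Dvoretzky problem for $\ell_1$: how well can an $n^{1-\eps}$-point subset of a given $n$-point subset of $\ell_1$ be embedded into Hilbert space? Distortion $O(1/\eps)$ is achievable in every metric space. For $\ell_1$, the linear theory of Euclidean sections predicts distortion $\eps^{-1/2}$ up to logarithmic factors. This is also the answer for the Hamming cube, the worst example previously known. We show that the prediction is false.
\begin{enumerate}
\item For every small $\eps$ and all large $n$, there is an $n$-point subset of $\ell_1$ in which every subset of size $n^{1-\eps}$ has Euclidean distortion at least $\eps^{-3/4}/\polylog(1/\eps)$. This improves the $\Omega(\eps^{-1/2})$ bound of Bartal, Linial, Mendel and Naor by a polynomial factor.
\item For infinitely many $n$, there is an $n$-point subset of $\ell_1$ in which every subset of density $\exp(-c(\log n)^{1/3})$ has Euclidean distortion at least $\sqrt{\log n}/(\log\log n)^{O(1)}$. Up to the $\log\log n$ factors, no $n$-point subset of $\ell_1$ has larger distortion.
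\end{enumerate}
\end{abstract}

\section{Introduction}

The Euclidean distortion $c_2(S)$ of a finite metric space $(S,d)$ is the least $\alpha$ for which some map $f$ into a Euclidean space satisfies $d(x,y)/\alpha\le |f(x)-f(y)|\le d(x,y)$ for all $x,y\in S$. The nonlinear Dvoretzky problem, also called the metric Ramsey problem, was introduced by Bourgain, Figiel and Milman~\cite{BFM}. It asks for the largest subset of a given space with distortion at most $\alpha$. For arbitrary metric spaces and large $\alpha$ the answer is known. Every $n$-point space has a subset of size $n^{1-\eps}$ with distortion $O(1/\eps)$~\cite{MN}, and expanders show that this is optimal~\cite{BLMN}.

In the linear theory, subspaces of $L_1$ have much larger Euclidean sections than general normed spaces~\cite{FLM,Kashin}. Every $k$-dimensional subspace of $L_1$ has a subspace of dimension at least $(1-\eps)k$ with distortion $\eps^{-1/2}\polylog(1/\eps)$, and the exponent $1/2$ is sharp for $\ell_1^k$~\cite{GG,PT}. The usual metric substitute for dimension is the logarithm of the number of points. This suggests the following question.

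\begin{center}
\emph{Does every $n$-point subset of $\ell_1$ contain $n^{1-\eps}$ points\\ whose Euclidean distortion is at most $\eps^{-1/2-o(1)}$?}
\end{center}

Two results point to a positive answer. Bartal, Linial, Mendel and Naor~\cite{BLMN}, who formulated the Ramsey problem for restricted classes of spaces, proved that the exponent for the Hamming cube is exactly $1/2$. Chang, Naor and Ren~\cite{CNR} proved that every $n$-point subset of $\ell_1$ has distortion $O(\sqrt{\log n})$. This confirms the prediction at $\eps=1/\log n$, where the cube is indeed the worst case~\cite{Enflo}. To our knowledge, for fixed $\eps$ nothing was known beyond the bounds $\Omega(\eps^{-1/2})$ and $O(1/\eps)$. Related work includes embeddings of cubes into dense subsets of cubes~\cite{KK}, and lower bounds of order $1/\eps$ for subsets of Euclidean space when the target must be an ultrametric~\cite{LMM}. The latter give no information about Hilbert targets.

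\subsection{Our Results}

We answer the question in the negative. Table~\ref{tab:results} compares our bound with the earlier ones.

Theorem~\ref{thm:main} gives, for all large $\alpha$ and all $n\ge\exp(\alpha^2\polylog\alpha)$, an $n$-point subset of $\ell_1$ in which every subset $S$ with $c_2(S)\le\alpha$ satisfies
\[
|S|\le n^{1-1/(\alpha^{4/3}\polylog\alpha)}.
\]
The previous bound was $O(n^{1-c/\alpha^2})$. The range of $n$ is optimal up to the polylogarithmic factor, because the whole space has distortion at most $\alpha$ when $\log n\le c\alpha^2$~\cite{CNR}. Since $\ell_1$ metrics have negative type, the same lower bound applies to that class.

We deduce this from Theorem~\ref{thm:dense}, which gives an $n$-point subset of $\ell_1$ whose subsets of density $\exp(-c(\log n)^{1/3})$ all have distortion $(\log n)^{1/2-o(1)}$. In contrast, the Hamming cube has subsets of this density with distortion $(\log n)^{1/3+o(1)}$.

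We do not improve the upper bound. The optimal exponent for $\ell_1$ therefore lies in $[3/4,1]$, and its value remains open.

\begin{table}[ht]
\centering
\begin{tabular}{|l|ll|ll|}
\hline
Class of spaces & \multicolumn{2}{c|}{Upper bound} & \multicolumn{2}{c|}{Lower bound}\\
\hline
All metric spaces & $O(1/\eps)$ & \cite{MN} & $\Omega(1/\eps)$ & \cite{BLMN}\\
Hamming cubes & $O(\eps^{-1/2}\log^{1/2}(1/\eps))$ & \cite{BLMN} & $\Omega(\eps^{-1/2})$ & \cite{BLMN}\\
Subsets of $\ell_1$, previous & $O(1/\eps)$ & \cite{MN} & $\Omega(\eps^{-1/2})$ & \cite{BLMN}\\
Subsets of $\ell_1$, new & & & $\eps^{-3/4}/\polylog(1/\eps)$ & Thm~\ref{thm:main}\\
\hline
\end{tabular}
\caption{The Euclidean distortion of the best subset of size $n^{1-\eps}$, in the worst $n$-point space of each class. Here $\eps$ is small and $n$ is large in terms of $\eps$.}
\label{tab:results}
\end{table}

\subsection{Our Techniques}

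Our space is the $\ell_1$ product of $m=L^2$ copies of a Laakso space~\cite{Laakso} with $L$ levels. It has $\exp(O(L^3))$ points and combines two classical obstructions. The product structure costs a factor $\sqrt m$, as in Enflo's argument for the cube~\cite{Enflo}. The branching at $L$ scales costs a factor $\sqrt L$, as in~\cite{LP,NR}. We show that every subset of density $e^{-L}$ still pays both factors. This gives distortion about $L^{3/2}$ with $\eps$ about $L^{-2}$.

The classical proofs average over paths and subcubes, and a subset this sparse can avoid almost all of them. We instead add Gaussian noise to a uniformly random point of the subset and study the conditional expectation of the embedding. The subset loses only $O(1)$ entropy at a typical scale. We use Talagrand's transportation inequality and Ball's Markov type inequality~\cite{Ball} to show that the derivative of the smoothed embedding has Frobenius norm at most about $1/\sqrt m$, as it would on the whole space.

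On the whole space, the derivatives at successive scales would form a martingale, and so would change little at some scale. This is the standard principle of quantitative differentiation; see~\cite{HN} for a heat flow version. On a subset the derivatives have a drift, which we control in the nuclear norm. We therefore use a potential that is quadratic on small singular values and linear on large ones. It yields a scale at which, outside a few directions, the change in the derivative is the sum of a matrix of small Frobenius norm and a matrix of small nuclear norm.

This does not make the embedding nearly affine, since it can jump across gaps in the subset. Our main technical lemma shows that it becomes nearly affine after $o(m)$ nats of information are revealed. The proof applies Han's inequality recursively to the increments of F\"ollmer's process~\cite{Follmer}, a way of revealing a random vector gradually that also underlies stochastic localization~\cite{Eldan}. Finally, revealing $o(m)$ nats cannot destroy the branching. We find two approximate parallelograms in the subset that share three vertices and have distant fourth vertices. The embedding nearly preserves both, so it nearly identifies the fourth vertices.

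\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Throughout, $L$ is a sufficiently large integer and $m=L^2$. The notation $\tO(\cdot)$ hides a factor $(\log L)^{O(1)}$, and logarithms are natural. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_F$, $\|\cdot\|_*$, $\|\cdot\|_{\rm op}$ for the Frobenius, nuclear and operator norms. The Gaussian measure $\cN(0,tI_m)$ is denoted by $\gamma_t$. Each use of $G$, $G'$ or $G''$ introduces a standard Gaussian vector independent of everything defined before it.

For a random vector $U$, let $\mmse(U\mid\cF)=\E|U-\E[U\mid\cF]|^2$. Let $\KL(U\mid\cF\,\|\,\nu)$ be the expected relative entropy of the conditional law of $U$ with respect to $\nu$. Both are numbers, and
\[
\KL(U\mid\cF,Z\,\|\,\nu)=\KL(U\mid\cF\,\|\,\nu)+I(U;Z\mid\cF).
\]

\paragraph{Entropy inequalities.} We use the chain rule, data processing and Pinsker's inequality, together with the following results.

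\begin{lemma}\label{lem:standard}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item {\rm(Log-Sobolev~\cite{Gross})} If $U$ has a smooth density $\rho$ with respect to $\gamma_t$, then $\KL(U\|\gamma_t)\le\frac t2\E|\nabla\log\rho(U)|^2$.
\item {\rm(Transportation~\cite{Tal})} If $\KL(U\|\cN(0,\Gamma))=\kappa<\infty$, then $U$ can be coupled with $U'\sim\cN(0,\Gamma)$ so that $\E|\Gamma^{-1/2}(U-U')|^2\le2\kappa$. The inverse is taken on the range of $\Gamma$.
\item {\rm(Han's inequality; see~\cite[Chapter 4]{BLM})} $\KL((U,U')\|\nu\otimes\nu)\le\KL(U\mid U'\,\|\,\nu)+\KL(U'\mid U\,\|\,\nu)$.
\item {\rm(I-MMSE~\cite{GSV})} If $\E|U|^2<\infty$ and $Z=U+\sigma G$, then $\mmse(U\mid Z)\le2\sigma^2I(U;Z)$.
\end{enumerate}
\end{lemma}

\paragraph{Matrices.} For a random matrix $M$ with singular values $\sigma_i(M)$, put $\|M\|_{(p)}=(\E\sum_i\sigma_i(M)^p)^{1/p}$.

\begin{lemma}[{\cite[Theorem 1]{RX}}]\label{lem:rx}
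For $1<p\le2$ and $M'=\E[M\mid\cF]$, we have $\|M\|_{(p)}^2\ge\|M'\|_{(p)}^2+(p-1)\|M-M'\|_{(p)}^2$.
\end{lemma}

For $\theta>0$, the Huber function of a matrix is
\begin{equation}\label{eq:huber}
H_\theta(M)=\max_{\|U\|_{\rm op}\le\theta}\Big(\langle M,U\rangle-\tfrac12\|U\|_F^2\Big)=\min_{M=B+N}\Big(\tfrac12\|B\|_F^2+\theta\|N\|_*\Big).
\end{equation}
Both extrema are attained at $U=B=[M]_\theta$, the matrix obtained from $M$ by truncating its singular values at $\theta$. In particular $0\le H_\theta(M)\le\frac12\|M\|_F^2$. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:huber}
Let $I-P$ and $I-Q$ be the orthogonal projections onto the spans of the left and right singular vectors of $M$ whose singular values exceed $\theta/2$. Then for every $M'$,
\[
H_\theta(M')\ge H_\theta(M)+\langle M'-M,[M]_\theta\rangle+H_{\theta/2}\big(P(M'-M)Q\big).
\]
\end{lemma}

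\begin{lemma}\label{lem:linear}
Let $\KL(U\|\gamma_t)=\kappa$, and let $M=B+N$ be a fixed matrix. Then
\[
I(U;MU+G)\le\tfrac32\sum_i\log\big(1+t\sigma_i(M)^2\big)+2\kappa\le3\big(t\|B\|_F^2+\sqrt t\,\|N\|_*+\kappa\big).
\]
\end{lemma}

\paragraph{Weighted smoothing.} Let $\rho$ be a smooth function on $\R^m$ that is bounded above and bounded away from zero. Let $\Phi$ be a smooth vector-valued map, and suppose both have bounded derivatives. Put $s=\nabla\log\rho$, $\bar\rho=\rho*\gamma_t$ and $\bar\Phi=((\rho\Phi)*\gamma_t)/\bar\rho$. Write $\E_x\varphi=((\rho\varphi)*\gamma_t)(x)/\bar\rho(x)$. The quotient rule gives
\begin{equation}\label{eq:quotient}
\nabla\log\bar\rho(x)=\E_xs,\qquad \nabla\bar\Phi(x)=\E_x\big[\nabla\Phi+(\Phi-\bar\Phi(x))s^\top\big].
\end{equation}

\section{The Hard Instance}\label{sec:space}

Laakso-type spaces are known to embed into $L_1$~\cite{GNRS,CK}. It is convenient to define ours directly by such an embedding.

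Let $\T=\R/\mathbb Z$, with distance $\|\cdot\|_\T$. Let $\psi$ be the $1$-periodic function equal to $\max\{0,\frac14-|x-\frac14|\}$ on $[0,1]$, and let $\psi_j(x)=4^{-j}\psi(4^jx)$. For $\beta,\omega\in\{\pm1\}^L$, set
\[
g_{\beta,\omega}(y)=\int_0^y\prod_{j=1}^L\big(1+\beta_j\omega_j\psi_j'(x)\big)\,dx.
\]
All factors are nonnegative. Integrating them out from the finest to the coarsest gives the following property for $0\le j\le L$.
\begin{itemize}
\item[$(*)$] Between consecutive multiples of $4^{-j-1}$, the factors of index at most $j$ are constant, and the product of the remaining factors has mean $1$.
\end{itemize}
In particular $g_{\beta,\omega}$ is nondecreasing, fixes all multiples of $1/4$, and defines a map $\T\to\T$.

\begin{definition}
Let $q=4^{2L}$. The space $\cX$ consists of the pairs $(h,b)$, where $h\in(q^{-1}\mathbb Z/\mathbb Z)^m$ and $b=(b_1,\dots,b_m)$ with $b_i\in\{\pm1\}^L$. It carries the pseudometric
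\[
d\big((h,b),(h',b')\big)=\frac1m\sum_{i=1}^m\E_\omega\big\|g_{b_i,\omega}(h_i)-g_{b_i',\omega}(h_i')\big\|_\T,
\]
where $\omega$ is uniform. We call $b_{1j},\dots,b_{mj}$ the bits of level $j$.
\end{definition}

Note that $|\cX|=2^{5L^3}$. The distance on $\T$ is an integral of the cut metrics of half-circles, so $d$ is an $\ell_1$ pseudometric. We remove the zero distances in Section~\ref{sec:dense}.

\begin{lemma}\label{lem:space}
We have $d((h,b),(h',b))\le\frac1m\sum_i\|h_i-h_i'\|_\T$. If $b$ and $b'$ differ only at level $j$, then
\[
d\big((h,b),(h,b')\big)\ge\frac2m\sum_{i:\,b_{ij}\ne b'_{ij}}\psi_j(h_i),
\]
and the distance is zero whenever this sum is zero.
\end{lemma}

\begin{proof}
The first claim holds because the integrand is nonnegative and has mean $1$ over $\omega$. Now let $\beta,\beta'$ differ only in bit $j$. The numbers $g_{\beta,\omega}(y)$ and $g_{\beta',\omega}(y)$ are within $1/4$ of each other, so their distance in $\T$ is their distance in $\R$. Since $\E_\omega[\omega_jg_{\beta,\omega}(y)]=\beta_j\psi_j(y)$, this distance has mean at least $2\psi_j(y)$.

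Their difference is $\pm2\int_0^y\psi_j'\prod_{l\ne j}(1+\beta_l\omega_l\psi_l')$. By $(*)$, applied at levels $j-1$ and $j$, the integral over each component of $\{\psi_j>0\}$ is zero. Hence the difference vanishes when $\psi_j(y)=0$.
\end{proof}

\section{Heat Flow on a Dense Subset}\label{sec:heat}

Fix $S\subseteq\cX$ with $|S|\ge e^{-L}|\cX|$, and a $1$-Lipschitz map $f$ from $S$ into a Euclidean space. In this section we smooth $f$ and find a scale at which its derivative is stable.

For $h\in\T^m$, let $\lfloor h\rfloor$ be obtained by rounding each coordinate down to a multiple of $1/q$. Put $F(h,b)=f(\lfloor h\rfloor,b)$ whenever $(\lfloor h\rfloor,b)\in S$. By Lemma~\ref{lem:space}, for $z\in\R^m$ we have
\begin{equation}\label{eq:lip}
|F(h+z,b)-F(h,b)|\le\|z\|_1/m+1/q
\end{equation}
whenever both values are defined.

Let $(h,b)$ be uniform on the domain of $F$, and abbreviate $F=F(h,b)$. Let $\xi_t$ be an independent Brownian motion in $\R^m$, and put $V_t=h+\xi_t\in\T^m$ and $\cG_t=\sigma(V_t,b)$. Let $\rho_t$ be the density of $(V_t,b)$ with respect to the uniform measure $\nu$ on $\T^m\times\{\pm1\}^{m\times L}$. Define
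\[
F_t=\E[F\mid\cG_t],\quad A_t=\nabla F_t,\quad s_t=\nabla\log\rho_t,\quad \cE(t)=\E|F-F_t|^2,\quad \Delta(t)=\KL((V_t,b)\|\nu).
\]
The first three are functions of $(V_t,b)$, and gradients are taken in $V_t$. The function $\Delta$ is nonincreasing and $\Delta(0)\le L$. Both $\rho_t$ and $\rho_tF_t$ solve the heat equation, so integration by parts gives
\begin{equation}\label{eq:derivs}
\cE'(t)=\E\|A_t\|_F^2,\qquad \Delta'(t)=-\tfrac12\E|s_t|^2.
\end{equation}
By~\eqref{eq:quotient}, $\E|s_t|^2$ is nonincreasing.

We also need crude moment bounds. Comparing two conditionally independent samples of $\xi_t$ given $\cG_t$ and using~\eqref{eq:lip} shows that, for each fixed $p$,
\begin{equation}\label{eq:crude}
(\E|F-F_t|^p)^{1/p}=O(\sqrt t+1/q).
\end{equation}
Differentiating the heat kernel gives $s_t=-\E[\xi_t\mid\cG_t]/t$ and $A_t=-\E[(F-F_t)\xi_t^\top\mid\cG_t]/t$. Hence $\sqrt t\,|s_t|$ and $\|A_t\|_F$ have $L_p$ norm $O(L)$ for $t\ge16^{-L}$.

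\subsection{A Variance Bound}

The next lemma improves~\eqref{eq:crude} by the factor $\sqrt m$ that comes from the product structure.

\begin{lemma}\label{lem:variance}
Let $t\ge16^{-L}$ and $K=\Delta(t/m^2)-\Delta(tm^2)$. Then $\cE(t)=\tO(t(1+K)/m)$.
\end{lemma}

\begin{proof}
Put $t'=t/m^2$, so that $1/q\le\sqrt{t'}$. Write $\varphi(V)=F_{t'}(V,b)$. Suppose $(V,b)$ and $(V+z,b)$ both have the law of $(V_{t'},b)$, where $z$ is random. Sample $h$ from its conditional law at each of the two points. Then~\eqref{eq:lip} and Jensen's inequality give
\begin{equation}\label{eq:smoothlip}
\big(\E|\varphi(V+z)-\varphi(V)|^2\big)^{1/2}\le\big((\E\|z\|_1^2)^{1/2}+3\sqrt t\,\big)/m.
\end{equation}

Let $w^*$ be a power of two between $m\log(2m)$ and $2m\log(2m)$. For $w\le w^*$, define a \emph{$w$-step} from $(V,b)$ as follows. Choose $w$ independent uniform coordinates, and let $\Gamma$ be the diagonal matrix whose $i$-th entry is $t$ times the number of times $i$ is chosen. Draw $U\sim\cN(0,\Gamma)$. Draw a conditionally independent copy $U'$ of $U$ given $(\Gamma,b,V+U)$, and move to $V+U-U'$. This Markov chain is reversible for the law of $(V_{t'},b)$. For fixed $\Gamma$, the chain rule and the translation invariance of $\nu$ give
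\[
\KL\big(U\mid b,V+U\,\|\,\cN(0,\Gamma)\big)=\Delta(t')-\KL((V+U,b)\|\nu)\le K,
\]
where we used $t'I+\Gamma\preceq tm^2I$. Therefore
\begin{equation}\label{eq:step}
\KL\big(U-U'\mid V,b,\Gamma\,\|\,\cN(0,2\Gamma)\big)\le K.
\end{equation}

Let $e_w$ be the $L_2$ norm of the change of $\varphi$ in a $w$-step. By~\eqref{eq:smoothlip}, $e_1=O(\sqrt t/m)$. The change in two consecutive $w$-steps has $L_2$ norm at most $\sqrt2e_w$, because $I-\Pi^2\preceq2(I-\Pi)$ for the self-adjoint transition operator $\Pi$.

Compare two such steps, having matrices $\Gamma_1,\Gamma_2$, with one $2w$-step from the same point having matrix $\Gamma=\Gamma_1+\Gamma_2$. By~\eqref{eq:step} and the chain rule, the two total displacements have conditional relative entropy at most $2K$ and $K$ with respect to $\cN(0,2\Gamma)$. By Lemma~\ref{lem:standard}(b), they can be coupled so that their difference $z$ satisfies
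\[
\E\|z\|_1^2\le\tr(2\Gamma)\,\E|(2\Gamma)^{-1/2}z|^2=O(wtK).
\]
Here $\tr\Gamma=2wt$ is deterministic. Now~\eqref{eq:smoothlip} yields $e_{2w}\le\sqrt2e_w+O(\sqrt{wt(1+K)}/m)$. Iterating,
\[
e_{w^*}=O\big(\log w^*\cdot\sqrt{w^*t(1+K)}/m\big).
\]

For $w=w^*$, every coordinate is chosen with probability at least $1/2$, and then $\Gamma\succeq tI$. Thus
\[
e_{w^*}^2=2\mmse(\varphi(V)\mid\Gamma,b,V+U)\ge\mmse(F_{t'}\mid\cG_{t'+t})\ge\cE(t)-\cE(t').
\]
Finally, $\cE(t')=O(t/m^2)$ by~\eqref{eq:crude}.
\end{proof}

\subsection{Finding a Stable Scale}

For $1\le j\le L$, let
\[
\delta_j=1+\Delta(16^{-j}/m^2)-\Delta(2\cdot16^{-j}m^2).
\]
Each time lies in $O(\log L)$ of these intervals, so $\sum_j\delta_j=O(L\log L)$. By Lemma~\ref{lem:variance} and~\eqref{eq:derivs}, we can choose $t_j\in[16^{-j},2\cdot16^{-j}]$ such that
\begin{equation}\label{eq:scales}
\cE(t_j)=\tO(t_j\delta_j/L^2),\qquad \E\|A_{t_j}\|_F^2=\tO(\delta_j/L^2),\qquad t_j\E|s_{t_j}|^2\le4\delta_j.
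\end{equation}
The second bound comes from the mean value theorem, and the third from integrating $\Delta'$ over $[t_j/2,t_j]$. From now on we write $V_j,\cG_j,\rho_j,F_j,A_j,s_j$ for the objects at time $t_j$. Let $k=\lfloor\log_{16}L\rfloor$, so that $t_{j+k}=\Theta(t_j/L)$.

\begin{lemma}\label{lem:stable}
There are an index $1\le j\le L-k$ with $\delta_j+\dots+\delta_{j+k}=\tO(1)$, and $\cG_j$-measurable orthogonal projections $P,Q$ of a common corank $r$, such that $\E r\le m/\log^2L$ and
\[
P(A_{j+k}-A_j)Q=B+N,\qquad \E\|B\|_F^2=\tO(L^{-3}),\qquad \E\|N\|_*=\tO(L^{-1}).
\]
The matrices $B,N$ are functions of $(A_j,A_{j+k})$, and their Frobenius norms are at most $\|A_{j+k}-A_j\|_F$.
\end{lemma}

\begin{proof}
By~\eqref{eq:quotient}, $A_j-\E[A_{j+1}\mid\cG_j]=\E[(F_{j+1}-F_j)s_{j+1}^\top\mid\cG_j]$. By Cauchy--Schwarz and~\eqref{eq:scales}, its expected nuclear norm is at most
\[
\big(\cE(t_j)\,\E|s_{j+1}|^2\big)^{1/2}=\tO\big((\delta_j+\delta_{j+1})/L\big).
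\]
Summing over $k$ consecutive scales with the Markov property gives
\begin{equation}\label{eq:drift}
\E\big\|A_j-\E[A_{j+k}\mid\cG_j]\big\|_*=\tO\big((\delta_j+\dots+\delta_{j+k})/L\big).
\end{equation}

Let $\theta=\Lambda/L^2$, where $\Lambda\ge1$ is chosen below. Let $P_j,Q_j$ be the projections of Lemma~\ref{lem:huber} for $M=A_j$, and put $\mathcal H_j=\E H_{\theta/2}(P_j(A_{j+k}-A_j)Q_j)$. That lemma gives
\[
\mathcal H_j\le\E H_\theta(A_{j+k})-\E H_\theta(A_j)+\theta\,\E\big\|A_j-\E[A_{j+k}\mid\cG_j]\big\|_*.
\]
By averaging, choose $J\in[L/2,L-k]$ with $\delta_{J+1}+\dots+\delta_{J+k}=\tO(1)$. Summing and using~\eqref{eq:scales} and~\eqref{eq:drift},
\[
\sum_{j=1}^J\mathcal H_j\le\sum_{j=J+1}^{J+k}\E\|A_j\|_F^2+\tO(\theta)=\Lambda\cdot\tO(L^{-2}).
\]
By Markov's inequality, some $j\le J$ has both $\mathcal H_j=\Lambda\cdot\tO(L^{-3})$ and $\delta_j+\dots+\delta_{j+k}=O(\log^2L)$. For this $j$,
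\[
\E r\le4\,\E\|A_j\|_F^2/\theta^2=\tO(m)/\Lambda^2.
\]
The hidden factors so far do not depend on $\Lambda$. Take $\Lambda$ to be a fixed power of $\log L$ for which $\E r\le m/\log^2L$. The optimal decomposition in~\eqref{eq:huber} then gives $B$ and $N$.
\end{proof}

\section{Compressing Maps with Small Derivative}\label{sec:compress}

In this section we show that a map whose derivative splits as in Lemma~\ref{lem:stable} can be approximated from $o(m)$ nats of information about its argument. The section does not use the space $\cX$, and its notation is local.

Let $(\Theta,X)$ be a random pair with $X\in\R^m$. Suppose that, given $\Theta$, the vector $X$ has density $\rho$ with respect to $\gamma_1$. Let $\Phi$ be a map from $\R^m$ to a Euclidean space. Both $\rho$ and $\Phi$ may depend on $\Theta$, and for each value of $\Theta$ they have the regularity assumed in~\eqref{eq:quotient}. Put $s=\nabla\log\rho(X)$.

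\begin{lemma}\label{lem:compress}
Suppose that $\nabla\Phi(X)=B+N$, where $B,N$ are functions of $(\Theta,X)$, and that
\begin{enumerate}[label=(\roman*)]
\item $\E|s|^2=\tO(L)$;
\item $\mmse\big(\Phi(X)\mid\Theta,\,X+G/\sqrt{L-1}\big)=\tO(L^{-3})$;
\item $\E\|B\|_F^2=\tO(L^{-3})$ and $\E\|N\|_*=\tO(L^{-1})$;
\item $|\Phi(X)|$, $|s|$, $\|B\|_F$ and $\|N\|_F$ have eighth moments $L^{O(1)}$.
\end{enumerate}
Then there is a random variable $Z$, generated from $(\Theta,X)$ and independent randomness, with
\[
I(X;Z\mid\Theta)\le m/\log L\qquad\text{and}\qquad\mmse(\Phi(X)\mid\Theta,Z)=\tO(L^{-3}).
\]
\end{lemma}

\begin{proof}
Let $(W_v)_{0\le v\le1}$ be a Brownian bridge from $0$ to $X$. Given $\Theta$, its law has density $\rho(W_1)$ with respect to Wiener measure. Let $\cW_v$ be generated by $\Theta$ and the path up to time $v$. Put $\rho_v=\rho*\gamma_{1-v}$ and $\Phi_v=((\rho\Phi)*\gamma_{1-v})/\rho_v$. We evaluate $\Phi_v$, $s_v=\nabla\log\rho_v$ and $M_v=\nabla\Phi_v$ at $W_v$. Then $\Phi_v=\E[\Phi(X)\mid\cW_v]$ and $s_v=\E[s\mid\cW_v]$.

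Let $v_0=1-1/L$. Hypothesis (ii) says that $\E|\Phi_1-\Phi_{v_0}|^2=\tO(L^{-3})$. We will take $Z$ to be a noisy copy of $\Phi_u$ for a suitable $u\ge v_0$.

\medskip\noindent\emph{Step 1: increments of the derivative.}
For $v\ge v_0$, formula~\eqref{eq:quotient} gives
\begin{equation}\label{eq:M}
M_v=B_v+N_v-(\Phi_v-\Phi_{v_0})s_v^\top,
\end{equation}
where $B_v=\E[B\mid\cW_v]$ and $N_v=\E[N+(\Phi_1-\Phi_{v_0})s^\top\mid\cW_v]$. By (i)--(iii), $\E\|N_1\|_*=\tO(1/L)$. By (iv), $\E\|N_1\|_*^2=L^{O(1)}$. For $p=1+1/\log L$, H\"older's inequality therefore gives $\|N_1\|_{(p)}=\tO(1/L)$. It follows that
\[
\phi(v)=L^2\|N_v\|_{(p)}^2+L^3\,\E|\Phi_v-\Phi_{v_0}|^2+L^{-1}\E|s_v|^2
\]
is nondecreasing on $[v_0,1]$ and bounded by $\tO(1)$.

For $v_0\le v\le v'\le1$, write $M_{v'}-M_v=(B_{v'}-B_v)+R$. We claim that
\begin{equation}\label{eq:increment}
\E\|B_{v'}-B_v\|_F^2=\tO(L^{-3}),\qquad \E\|R\|_*=\tO\big(\sqrt{\phi(v')-\phi(v)}/L\big).
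\end{equation}
The first bound follows from (iii). For the contribution of $N_{v'}-N_v$ to $R$, use Lemma~\ref{lem:rx}. Our matrices have rank at most $m$, so $\E\|\cdot\|_*\le m^{1-1/p}\|\cdot\|_{(p)}\le e^2\|\cdot\|_{(p)}$. The rest of $R$ has nuclear norm at most $|\Phi_{v'}-\Phi_v||s_{v'}|+|\Phi_v-\Phi_{v_0}||s_{v'}-s_v|$, and Cauchy--Schwarz proves the claim.

\medskip\noindent\emph{Step 2: choosing $u$.}
Let $i_0=\lceil\log_2(2L)\rceil$ and $i_1=\lceil C_1\log_2L\rceil$, where $C_1$ is a large constant. For $u$ uniform in $[1-\frac1{2L},1]$ and $i\ge i_0$, the mean of $\phi(u)-\phi(u-2^{-i})$ is at most $2L2^{-i}\phi(1)$. By Markov's inequality and a union bound, we can fix $u$ so that this difference is $\tO(L2^{-i})$ for all $i_0\le i\le i_1$.

For $0\le i\le i_1$, define
\[
\tau_i=u2^{-i},\qquad \cF_i=\cW_{u-\tau_i},\qquad U_i=W_u-W_{u-\tau_i},\qquad
M^{(i)}=\begin{cases}M_{u-\tau_i},&i\ge i_0,\\0,&i<i_0.\end{cases}
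\]
Each difference $M^{(i+1)}-M^{(i)}$ has an $\cF_{i+1}$-measurable decomposition $B'+R$ with
\begin{equation}\label{eq:level}
\E\|B'\|_F^2=\tO(L^{-3}),\qquad \E\|R\|_*=\tO\big(\sqrt{\tau_i/L}\big).
\end{equation}
For $i\ge i_0$ this is~\eqref{eq:increment}. For $i=i_0-1$ it follows from~\eqref{eq:M}, since $\tau_i=\Theta(1/L)$. For smaller $i$ the difference is zero.

The matrix $M_u-M^{(i_1)}$ also has a decomposition satisfying~\eqref{eq:level} with $i=i_1$. By (iv), $\E\|R\|_F^4=L^{O(1)}$, with an exponent independent of $C_1$. Since $\E\|R\|_F^2\le(\E\|R\|_*)^{2/3}(\E\|R\|_F^4)^{1/3}$, a large enough $C_1$ ensures
\begin{equation}\label{eq:last}
\E\|M_u-M^{(i_1)}\|_F^2=\tO(L^{-3}).
\end{equation}

\medskip\noindent\emph{Step 3: a recursion for the information.}
Given $\cF_i$, the density of $U_i$ with respect to $\gamma_{\tau_i}$ is proportional to $\rho_u(W_{u-\tau_i}+\cdot)$. By the log-Sobolev inequality,
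\[
\kappa_i:=\KL(U_i\mid\cF_i\,\|\,\gamma_{\tau_i})=\tO(\tau_iL).
\]
For a parameter $\lambda>0$, put $\sigma_i=\sqrt{i_1-i+1}/\lambda$ and
\[
Y_i=\Phi_u-M^{(i)}U_i+\sigma_iG,\qquad J_i=I(U_i;Y_i\mid\cF_i).
\]

Let $i<i_1$ and write $U_i=U'+U_{i+1}$. Given $\cF_i$, the two summands are exchangeable, and $Y_i$ depends on them only through their sum. Han's inequality gives
\begin{align*}
J_i&\le\KL\big((U',U_{i+1})\mid\cF_i,Y_i\,\|\,\gamma_{\tau_{i+1}}\otimes\gamma_{\tau_{i+1}}\big)\\
&\le2\KL(U_{i+1}\mid\cF_i,U',Y_i\,\|\,\gamma_{\tau_{i+1}})=2\kappa_{i+1}+2I(U_{i+1};Y_i\mid\cF_{i+1}).
\end{align*}
The equality uses the Markov property of $W$ given $\Theta$. Up to an $\cF_{i+1}$-measurable shift, $Y_i$ can be generated as the sum of $Y_{i+1}$ and $(M^{(i+1)}-M^{(i)})U_{i+1}+G'/\lambda$. These two observations have independent noises. Their joint information about $U_{i+1}$ is therefore at most the sum of their separate informations. Applying Lemma~\ref{lem:linear} and~\eqref{eq:level} to the second one, we obtain
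\begin{equation}\label{eq:recursion}
J_i\le2J_{i+1}+\tau_i\cdot\tO\big(\lambda^2L^{-3}+\lambda L^{-1/2}+L\big).
\end{equation}

At the last level, apply the log-Sobolev inequality to the law of $U_{i_1}$ given $(\cF_{i_1},Y_{i_1})$. The logarithmic gradient of its density with respect to $\gamma_{\tau_{i_1}}$ is $s_u+\lambda(M_u-M^{(i_1)})^\top G$, where $G$ is the noise in $Y_{i_1}$. By~\eqref{eq:last},
\[
J_{i_1}=\tau_{i_1}\cdot\tO(L+\lambda^2L^{-3}).
\]
Since $2^i\tau_i\le1$ and $i_1=O(\log L)$, iterating~\eqref{eq:recursion} gives
\[
J_0=\tO(\lambda^2L^{-3}+\lambda L^{-1/2}+L).
\]

Take $\lambda=L^{5/2}/\log^{C_2}L$, with $C_2$ large enough that $J_0\le m/\log L$. Let $Z=Y_0=\Phi_u+\sigma_0G$. Data processing gives $I(X;Z\mid\Theta)\le I(W_u;Z\mid\Theta)=J_0$. By Lemma~\ref{lem:standard}(d), $\mmse(\Phi_u\mid\Theta,Z)\le2\sigma_0^2J_0=\tO(L^{-3})$. Finally, $\E|\Phi(X)-\Phi_u|^2=\tO(L^{-3})$ because $u\ge v_0$.
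\end{proof}

\section{Lower Bound for Euclidean Subsets}

\subsection{Affine Approximation}

We return to the setting of Section~\ref{sec:heat} and fix the index $j$ from Lemma~\ref{lem:stable}. Put
\[
a=\sqrt{t_j-t_{j+k}},\qquad X=(\xi_{t_{j+k}}-\xi_{t_j})/a,\qquad \zeta=-\xi_{t_{j+k}}.
\]
Then $4^ja\in[\frac12,2]$, $V_{j+k}=V_j+aX$ and $h=V_j+aX+\zeta$. By the translation invariance of $\nu$,
\begin{equation}\label{eq:total}
\KL\big((V_j,b,X,\zeta)\,\|\,\nu\otimes\gamma_1\otimes\gamma_{t_{j+k}}\big)=\Delta(0)\le L.
\end{equation}
Given $\cG_j$, the density of $X$ with respect to $\gamma_1$ is proportional to $\rho_{j+k}(V_j+ax,b)$.

\begin{lemma}\label{lem:affine}
There is a random variable $Z$, generated from $(V_j,b,X)$ and independent randomness, with
\[
I(X;Z\mid\cG_j)=O(m/\log L)\qquad\text{and}\qquad\mmse(F-aA_jX\mid\cG_j,Z)=\tO(a^2L^{-3}).
\]
\end{lemma}

\begin{proof}
Let $\Psi(x)=a^{-1}\big(F_{j+k}(V_j+ax,b)-F_j\big)-A_jx$, so that $\nabla\Psi(X)=A_{j+k}-A_j$. We have
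\[
F-aA_jX=F_j+a\Psi(X)+(F-F_{j+k}).
\]
The last term has second moment $\tO(a^2L^{-3})$ by~\eqref{eq:scales}. So it suffices to estimate $\Psi(X)$ with mean squared error $\tO(L^{-3})$. By~\eqref{eq:crude} and the bounds following it, $\Psi(X)$ has $L_p$ norm $O(L^2)$ for each fixed $p$. We construct $Z=(Z_1,Z_2,Z_3)$ in three parts.

First we reveal the exceptional directions in the domain. Let $T=Q+L^{-1}(I-Q)$ and $T'=(I-T^2)^{1/2}$, and make the orthogonal change of variables
\[
X'=TX+T'G,\qquad Z_1=T'X-TG.
\]
Then $X=TX'+T'Z_1$. The matrix $T^{-1}T'$ has rank $r$ and operator norm at most $L$. By Lemma~\ref{lem:linear} and~\eqref{eq:total},
\[
I(X;Z_1\mid\cG_j)=O(\E r\cdot\log L+L)=O(m/\log L).
\]

Next we apply Lemma~\ref{lem:compress} to $X'$, with $\Theta=(V_j,b,Z_1)$ and $\Phi(x')=P\Psi(Tx'+T'Z_1)$. Given $\Theta$, the density of $X'$ with respect to $\gamma_1$ is proportional to $\rho_{j+k}(V_j+aTx'+aT'Z_1,b)$. Its logarithmic gradient is $aTs_{j+k}$, so (i) follows from~\eqref{eq:scales}. Moreover,
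\[
\nabla\Phi(X')=B+N+L^{-1}P(A_{j+k}-A_j)(I-Q).
\]
The last term has mean squared Frobenius norm $\tO(L^{-4})$. Absorbing it into $B$ gives (iii). The crude moment bounds give (iv).

For (ii), put $\eta=1/\sqrt{L-1}$. From $\Theta$ and $X'+\eta G'$ we can generate
\[
\widetilde X=T(X'+\eta G')+T'Z_1+\eta T'G''=X+\eta\widetilde G,
\]
where $\widetilde G=TG'+T'G''$ is a standard Gaussian independent of $(h,b,\xi)$. Then $V_j+a\widetilde X$ is $V_{j+k}$ plus independent noise of variance $a^2\eta^2$. Since $t_{j+k}+a^2\eta^2\le6\cdot16^{-j-k}\le t_{j+k-1}$, we can estimate $F_{j+k}$ with mean squared error at most $\cE(t_{j+k-1})=\tO(a^2L^{-3})$. Also, $A_j\widetilde X$ estimates $A_jX$ with mean squared error $\eta^2\E\|A_j\|_F^2=\tO(L^{-3})$. This proves (ii). We obtain $Z_2$ with $I(X;Z_2\mid\cG_j,Z_1)\le m/\log L$ and
\[
\mmse(P\Psi(X)\mid\cG_j,Z_1,Z_2)=\tO(L^{-3}).
\]

Finally we reveal the exceptional directions in the range. Let $Z_3=(I-P)\Psi(X)+L^{-3}G$, with fresh noise. Given $\cG_j$, the signal lies in a fixed subspace of dimension $r$. The Gaussian capacity bound shows that its information is at most $\frac r2\log(1+y/r)$, where $y=L^6\E[|\Psi(X)|^2\mid\cG_j]$; it is zero if $r=0$. We have $r\log(1+y/r)\le10r\log L+yL^{-10}$ and $\E y=O(L^{10})$. Hence $I(X;Z_3\mid\cG_j)=O(m/\log L)$. By Lemma~\ref{lem:standard}(d), $Z_3$ determines $(I-P)\Psi(X)$ with mean squared error $O(L^{-4})$.

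Since $Z_3$ is conditionally independent of $(Z_1,Z_2)$ given $(\cG_j,X)$, the three information bounds add.
\end{proof}

\subsection{Lower Bound for Dense Subsets}\label{sec:dense}

We now use the branching at level $j$ to find a pair that $f$ contracts.

\begin{lemma}\label{lem:fork}
If $|f(x)-f(y)|\ge d(x,y)/\alpha$ for all $x,y\in S$, then $1/\alpha=\tO(L^{-3/2})$.
\end{lemma}

\begin{proof}
Let $\mathcal U=(V_j,b,Z)$, with $Z$ from Lemma~\ref{lem:affine}. By~\eqref{eq:total},
\[
\kappa:=\KL\big((X,\zeta)\mid\mathcal U\,\|\,\gamma_1\otimes\gamma_{t_{j+k}}\big)\le L+I(X;Z\mid\cG_j)=o(m).
\]
Given $\mathcal U$, draw two independent copies $(X^1,\zeta^1)$ and $(X^4,\zeta^4)$ of $(X,\zeta)$. Then draw $((X^2,\zeta^2),(X^3,\zeta^3))$ as a conditionally independent copy of this pair given $\mathcal U$ and $X^1+X^4$. Put $h^l=V_j+aX^l+\zeta^l$ and $\mathbf h=(h^1,\dots,h^4)$.

Each $(\mathcal U,X^l,\zeta^l)$ has the law of $(\mathcal U,X,\zeta)$. In particular each $F(h^l,b)$ is defined. Since $X^1+X^4=X^2+X^3$, the affine approximations of Lemma~\ref{lem:affine} cancel, and
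\begin{equation}\label{eq:parallelogram}
\E\big|F(h^1,b)+F(h^4,b)-F(h^2,b)-F(h^3,b)\big|=\tO(aL^{-3/2}).
\end{equation}

Let $\pi$ be the law of $(\mathbf h,b)$ obtained by the same construction from the product measure in~\eqref{eq:total}, without $Z$. By the chain rule, each of the two pairs contributes at most $2\kappa$ to the relative entropy. Hence
\begin{equation}\label{eq:close}
\KL((\mathbf h,b)\|\pi)\le L+4\kappa=o(m).
\end{equation}
Under $\pi$, the bits $b$ are uniform and independent of $\mathbf h$, and the $m$ quadruples $(h_i^1,\dots,h_i^4)$ are independent and identically distributed.

Call a coordinate $i$ a \emph{fork} if the entries of $4^j(h_i^1,h_i^2,h_i^3,h_i^4)$ are within $0.05$ of those of $(0.6,\,0.9,\,0.9,\,0.2)$ modulo $1$. Under $\pi$ this has probability bounded below by an absolute constant. Indeed, $V_j$ is uniform, $X_i^2-X_i^1$ and $X_i^3-X_i^1$ are independent standard Gaussians, $4^ja\in[\frac12,2]$, and $4^j\zeta_i^l$ has variance $O(1/L)$. The fourth position is consistent because $0.9+0.9-0.6\equiv0.2$. Relative entropy with respect to a product measure is superadditive. So~\eqref{eq:close} and Pinsker's inequality show that the expected number of forks under the true law is $\Omega(m)$.

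Form $b'$ by resampling the level-$j$ bits at the forks, conditionally on $\mathbf h$ and all other bits. Then $(\mathbf h,b')$ has the law of $(\mathbf h,b)$. For a fork $i$, let $p_i$ be the conditional probability that $b_{ij}=1$. The chain rule, Pinsker's inequality and~\eqref{eq:close} give
\[
\E\sum_{\text{forks }i}2(p_i-\tfrac12)^2=o(m).
\]
Bit $b_{ij}$ changes with conditional probability $\frac12-2(p_i-\frac12)^2$. Thus $\Omega(m)$ bits change in expectation.

At a fork, $\psi_j(\lfloor h_i^l\rfloor)=0$ for $l=1,2,3$, while $\psi_j(\lfloor h_i^4\rfloor)\ge4^{-j}/10$. By Lemma~\ref{lem:space}, $F(h^l,b)=F(h^l,b')$ for $l=1,2,3$, and
\[
\E\,d\big((\lfloor h^4\rfloor,b),(\lfloor h^4\rfloor,b')\big)=\Omega(a).
\]
On the other hand, applying~\eqref{eq:parallelogram} to both $b$ and $b'$ gives $\E|F(h^4,b)-F(h^4,b')|=\tO(aL^{-3/2})$. The lemma follows.
\end{proof}

\begin{theorem}\label{thm:dense}
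There is an absolute constant $C$ such that the following holds for every sufficiently large integer $L$. There is a set $\cX_L\subset\ell_1$ of $2^{5L^3}$ points in which every subset $S$ with $|S|\ge e^{-L}|\cX_L|$ has $c_2(S)>L^{3/2}/\log^CL$.
\end{theorem}

\begin{proof}
Choose $C$ so that Lemma~\ref{lem:fork} rules out $\alpha=L^{3/2}/\log^CL$. For $\eta>0$, the metric $d_\eta(x,y)=d(x,y)+\eta\mathbf 1[x\ne y]$ on $\cX$ embeds isometrically into $\ell_1$. Suppose the conclusion fails for a sequence $\eta\to0$. Along a subsequence the offending set $S$ is fixed, and its embeddings into $\R^{|S|}$ converge after translation. The limit contradicts Lemma~\ref{lem:fork}. So we may take $\cX_L=(\cX,d_\eta)$ for a small $\eta$.
\end{proof}

\subsection{Lower Bound for All Sizes}

It remains to pass to every large $n$. We use the metric composition argument of~\cite{BLMN}.

\begin{theorem}\label{thm:main}
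There is an absolute constant $C$ such that the following holds for all $\alpha\ge C$ and $n\ge\exp(\alpha^2\log^C\alpha)$. There is an $n$-point subset of $\ell_1$ in which every subset $S$ with $c_2(S)\le\alpha$ satisfies
\[
|S|\le n^{1-1/(\alpha^{4/3}\log^C\alpha)}.
\]
\end{theorem}

\begin{proof}
Choose $L=\alpha^{2/3}(\log\alpha)^{O(1)}$ so that the distortion bound in Theorem~\ref{thm:dense} is at least $2\alpha$. Let $n_0=2^{5L^3}$, and write $e^{-L}=n_0^{-\eps}$, so that $\eps=\Theta(L^{-2})$. For $C$ large enough we have $n\ge n_0$. Choose $w\ge1$ with $n_0^w\le n<n_0^{w+1}$.

Give $\cX_L^w$ the $\ell_1$ metric $\sum_{i=1}^w\eta^i\|x_i-y_i\|_1$, where $\eta>0$ is small. Let $S\subseteq\cX_L^w$ have $c_2(S)\le\alpha$. Fix a prefix, and choose one element of $S$ for each letter that follows this prefix in $S$. For small $\eta$, the distances between the chosen elements agree with the distances between those letters up to scaling and a factor $2$. So the set of letters has distortion at most $2\alpha$, and it has fewer than $n_0^{1-\eps}$ elements. It follows that $|S|\le n_0^{(1-\eps)w}$.

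Now take $\lceil n/n_0^w\rceil$ disjoint translates of $\cX_L^w$ in $\ell_1$, and keep any $n$ of the points. Since $n_0^w\ge\sqrt n$, a subset with distortion at most $\alpha$ has size at most
\[
2n\cdot n_0^{-\eps w}\le2n^{1-\eps/2}\le n^{1-\eps/4}.
\]
The last inequality uses $n^{\eps/4}\ge e^{L/4}\ge2$.
\end{proof}

\appendix
\section{Omitted Proofs in Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:huber}]
Let $U=[M]_\theta$ and $W=[P(M'-M)Q]_{\theta/2}$. Then $W=PWQ$ and $U=(I-P)U(I-Q)+PMQ$. Both $PMQ$ and $W$ have operator norm at most $\theta/2$, so $\|U+W\|_{\rm op}\le\theta$. Also $\langle U,W\rangle=\langle M,W\rangle$. Using $U+W$ in the maximum in~\eqref{eq:huber} gives
\[
H_\theta(M')\ge\Big(\langle M,U\rangle-\tfrac12\|U\|_F^2\Big)+\langle M'-M,U\rangle+\Big(\langle M'-M,W\rangle-\tfrac12\|W\|_F^2\Big).
\]
The two brackets equal $H_\theta(M)$ and $H_{\theta/2}(P(M'-M)Q)$.
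\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
By rescaling, assume $t=1$. Let $\Sigma=I+MM^\top$ and $T=M^\top\Sigma^{-1}M$. Then $0\preceq T\preceq I$ and $\tr T\le\log\det\Sigma$. Comparing the output with $\cN(0,\Sigma)$ gives
\[
I(U;MU+G)\le\E\KL\big(\cN(MU,I)\,\|\,\cN(0,\Sigma)\big)\le\tfrac12\log\det\Sigma+\tfrac12\E[U^\top TU].
\]
By Lemma~\ref{lem:standard}(b), $\E[U^\top TU]\le2\tr T+4\kappa$. This proves the first inequality.

For the second, note that $\log(1+x^2)$ is at most $x^2$ for $0\le x\le1$, and at most $2x-1$ for $x\ge1$. Hence $\log\det\Sigma\le2H_1(M)\le\|B\|_F^2+2\|N\|_*$.
\end{proof}

\end{document}
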